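\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{proposition}{\bf Proposition}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}

\theoremstyle{remark}
\newtheorem*{example}{\bf Example}
\newtheorem{question}{\bf Question}

\def\sm{\smallsetminus}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\P{{\mathbb P}}
\def\bP{{\mathbf P}}
\def\cA{{\mathcal A}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\def\pf{{\mathcal P}_f}
\def\Rat{{\rm Rat}}
\def\D{{\rm D}}
\def\dz{{\rm d}z}
\def\Tr{\operatorname{Tr}}
\def\res{\operatorname{res}}

\title{Rigidity of Multipliers in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
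Let $f$ be a separable rational map of degree at least $2$ over an algebraically closed field of characteristic $p$. We determine when the multipliers of $f$ lie in a finitely generated field, and when $f$ belongs to a nontrivial family with constant multipliers. In both cases $f$ multiplies a pluridifferential by a constant, so it is a Latt\`es map or a quotient of a map $az+v(z^p)$ or $z^mv(z^p)$. There is no restriction on $p$ or on the ramification. In particular, McMullen's theorem on isospectral families holds for tamely ramified maps in every characteristic, although Thurston rigidity does not.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Let $K$ be an algebraically closed field of characteristic $p\geq 0$, and let $k\subset K$ be an algebraically closed subfield. We fix $D\geq 2$ and write $\Rat_D(K)$ for the set of rational maps $f:\P^1\to\P^1$ of degree $D$ over $K$. Such a map is {\em separable} if $f'\neq 0$, {\em tamely ramified} if none of its local degrees vanishes in $K$, and {\em isotrivial} if it is conjugate to an element of $\Rat_D(k)$. The multipliers of an inseparable map are all $0$, so we only consider separable maps.

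Buff, Epstein and Koch \cite{bek} studied the Thurston pushforward operator of a postcritically finite map over $\C$. Up to finitely many values, its eigenvalues are the $m$-th roots of $1/\mu$, where $\mu$ is the multiplier of a cycle of period $m$. They deduce from Thurston rigidity \cite{dh} that the eigenvalues are algebraic. We study the opposite problem, for all rational maps and over all fields: what does the arithmetic of the multipliers say about the map?

Over $\C$ there are two basic answers. McMullen \cite{mcm} proved that an algebraic family with constant multipliers is trivial or consists of flexible Latt\`es maps. Huguin \cite{huguin} proved that a map whose multipliers lie in a number field is a power map, a Chebyshev map or a Latt\`es map. This extends a conjecture of Milnor \cite{milnor} proved by Ji and Xie \cite{jx}; see \cite{fg} for finitely generated subfields of $\C$. These proofs use complex analysis, and both statements are false when $p>0$, as the maps $az+v(z^p)$ show.

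The closest earlier work is that of Levy \cite{levy}, who gave this example. For $p>D$, he proved that the multipliers determine a generic map up to finitely many choices, and he conjectured that the Latt\`es maps are the only exceptions. He also suggested that McMullen's theorem should hold for tamely ramified maps. We find all the exceptions to both theorems, in every characteristic.

A {\em pluridifferential of weight} $N\geq 1$ is a nonzero expression $\Omega=h(z)(\dz)^N$, with $h$ rational. We call a separable map $f$ {\em special} if
\[f^*\Omega=c\,\Omega\quad\text{for some pluridifferential }\Omega\text{ and some }c\in K^*.\]
For $p=0$, the special maps are the power, Chebyshev and Latt\`es maps (compare \cite{milnor}). Invariant forms modulo $p$ were considered by Buium \cite{buium}. In \S\ref{sec:special}, we list the special maps in general.

\begin{theorem}\label{theo:list}
A separable map $f\in\Rat_D(K)$ is special if and only if, after conjugation, $f\circ\Theta=\Theta\circ g$, where $\Theta:C\to\P^1$ is a cyclic cover whose degree $N$ is nonzero in $K$, and $g:C\to C$ is of one of the following types.
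\begin{itemize}
\item[(E)] $C$ has genus one, $g$ is separable, and $N\in\{2,3,4,6\}$.
\item[(M)] $C=\P^1$, $g(z)=z^mv(z^p)$ with $m\neq 0$ in $K$, and $\Theta(z)=z$ or $z+1/z$.
\item[(A)] $p>0$, $C=\P^1$, $g(z)=az+v(z^p)$ with $a\neq0$, and $\Theta(z)=z^N$ with $N\leq D+1$.
\end{itemize}
Here $v\in K(z)$, and $v$ is constant if $p=0$.
\end{theorem}

In \S\ref{sec:twisted}, we compare the traces of two families of twisted Thurston operators and obtain the first rigidity theorem.

\begin{theorem}\label{theo:fg}
Let $f\in\Rat_D(K)$ be separable. The multipliers of $f$ generate a finitely generated field if and only if $f$ is special.
\end{theorem}

The main case is that of finite fields, and the others follow by reduction. For $p=0$ this is an algebraic proof of Huguin's theorem, and it gives more.

\begin{corollary}\label{coro:residue}
Let $f\in\Rat_D(\Qbar)$ be a map which is not special. For all but finitely many primes $\ell$, at every place of $\Qbar$ above $\ell$, the multipliers of $f$ are integral and their reductions generate an infinite field.
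\end{corollary}

In \S\ref{sec:bad}--\S\ref{sec:continuation}, we study degenerate maps and obtain the second rigidity theorem.

\begin{theorem}\label{theo:iso}
Assume $p>0$, and let $f\in\Rat_D(K)$ be separable and not isotrivial. All but finitely many cycles of $f$ have their multiplier in $k$ if and only if $f^*\Omega=c\,\Omega$ for some pluridifferential $\Omega$ and some $c\in k^*$.
\end{theorem}

The two corollaries below confirm Levy's expectations.

\begin{corollary}\label{coro:tame}
Assume $p>0$, and let $f\in\Rat_D(K)$ be tamely ramified. If all but finitely many cycles of $f$ have their multiplier in $k$, then $f$ is isotrivial or a flexible Latt\`es map.
\end{corollary}

\begin{corollary}\label{coro:finite}
There is an integer $n$, depending only on $D$, with the following property. In any characteristic $p>0$, only finitely many conjugacy classes of separable maps in $\Rat_D(k)$ which are not special share the same multipliers at the fixed points of $f,f^{\circ2},\ldots,f^{\circ n}$.
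\end{corollary}

McMullen deduces his theorem from Thurston rigidity. This route is not available for Corollary \ref{coro:tame}: in \S\ref{sec:pcf} we give a nontrivial family of tamely ramified postcritically finite maps which are not Latt\`es maps. Our proof borrows two ideas. The use of homoclinic orbits comes from Ji and Xie \cite{jx}, who apply it at complex repelling cycles. The maps in \S\ref{sec:segment} are the affine Bernoulli maps of Favre and Rivera-Letelier \cite{fr2}. We end with some open questions in \S\ref{sec:questions}.

\section{Special rational maps}\label{sec:special}

\subsection{First properties}

\begin{example}
For $p>0$, the maps $z+t+z^{-p}$ preserve $\dz$, and all their multipliers equal $1$. The only critical point is $0$ and its image is $\infty$, so $t^{p+1}$ is a conjugacy invariant. This is a nontrivial family with constant multipliers.
\end{example}

\begin{lemma}\label{lem:first}
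Let $g$ be a separable endomorphism of degree at least $2$ of a smooth projective curve, and let $\Omega$ be a pluridifferential of weight $N$ on this curve.
\begin{enumerate}
\item If $g^*\Omega=c\,\Omega$, then $\Omega$ has no zero. The multiplier $\mu$ of a cycle of period $m$ which avoids the poles of $\Omega$ satisfies $\mu^N=c^m$.
\item If $(g^{\circ n})^*\Omega=c\,\Omega$, then $g^*\Omega=c'\,\Omega$ for an $n$-th root $c'$ of $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Counting multiplicities, $g^*\Omega$ has at least $\deg(g)$ times as many zeros as $\Omega$. So $\Omega$ has none. The formula for $\mu$ is the chain rule. In (2), the function $\phi:=g^*\Omega/\Omega$ satisfies $\phi\circ g^{\circ n}=\phi$, so it has degree $0$.
\end{proof}

Part (1) gives the ``if'' direction of Theorems \ref{theo:fg} and \ref{theo:iso}.

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{theo:list}]
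In the three cases, let $\omega$ be a nonzero holomorphic $1$-form, $\dz/z$, and $\dz$ respectively. Then $g^*\omega$ is a constant multiple of $\omega$, and $\omega^N$ descends through $\Theta$. So $f$ is special.

Conversely, assume $f^*\Omega=c\,\Omega$ with $\Omega=h\,(\dz)^N$ and $N$ minimal, so that
\[(h\circ f)\cdot (f')^N=c\,h.\]
By minimality, $h$ is not an $\ell$-th power for any prime $\ell$ dividing $N$. If $p>0$ divided $N$, then ${\rm d}h/h$ would be a nonzero $1$-form invariant by $f$, contradicting minimality. So $N\neq0$ in $K$, and $y^N=h(z)$ defines an irreducible cyclic cover $\Theta:C\to\P^1$ of degree $N$.

Set $\omega:=y\,\dz$ and choose $a$ with $a^N=c$. The formula $g(z,y):=\bigl(f(z),ay/f'(z)\bigr)$ defines a separable lift of $f$ of degree $D$, with $g^*\omega=a\omega$. It commutes with a generator $\sigma$ of the deck group, and $\sigma^*\omega=\zeta\omega$ with $\zeta$ of order $N$. By Lemma \ref{lem:first}, $\omega$ has no zero. There are three possibilities.

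If $C$ has genus one, then $N\neq1$, so $\sigma$ has a fixed point and $N\in\{2,3,4,6\}$.

If $C=\P^1$ and $\omega$ has two simple poles, we may take $\omega=\dz/z$. Then $g'/g=a/z$. Thus $a$ is the image in $K$ of the order $m$ of $g$ at $0$, and $g/z^m$ has zero derivative. Since $\sigma$ permutes $\{0,\infty\}$, we have $\zeta=\pm1$. If $N=2$, we rescale so that $\sigma(z)=1/z$.

If $C=\P^1$ and $\omega$ has a double pole, we may take $\omega=\dz$. Then $g'=a$, so $p>0$ and $g=az+v(z^p)$. After a translation, $\sigma(z)=\zeta z$. Then $g(z)=zR(z^N)$ with $R$ nonconstant, whence $D\geq N-1$.
\end{proof}

\begin{lemma}\label{lem:closed}
The special maps form a closed subset of the open subscheme of separable maps in $\Rat_D$ over $\Z$.
\end{lemma}

\begin{proof}
Let $R_f$ be the divisor of $\D f$, of degree $2D-2$. By Lemma \ref{lem:first}, $f$ is special with weight $N$ if and only if there is an effective divisor $E$ of degree $2N$ such that
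\begin{equation}\label{eq:divisor}
f^*E=E+NR_f.
\end{equation}
This is a closed condition on $(f,E)$, and $E$ ranges over a projective space. By Theorem \ref{theo:list}, we may take $N\leq\max(6,D+1)$.
\end{proof}

A {\em flexible Latt\`es map} is the quotient by $\pm1$ of a map $w\mapsto mw+b$ on an elliptic curve, where $m\in\Z$ and $2b=0$.

\begin{lemma}\label{lem:tame}
A tamely ramified special map is isotrivial or a flexible Latt\`es map.
\end{lemma}

\begin{proof}
The map $g$ of Theorem \ref{theo:list} is tamely ramified, since $f$ and $\Theta$ are. In type (A), each pole of $g$ in $K$ has order divisible by $p$. So $g$ is a polynomial with constant derivative, and it is wildly ramified at $\infty$. This is impossible. In type (M), $g$ has no zero or pole in $K^*$, so $g=bz^m$, with $b=\pm1$ if $N=2$. Thus $f$ is isotrivial.

In type (E), take a fixed point of $\sigma$ as origin and write $g=\phi+b$, with $\phi$ an isogeny. Then $\sigma(b)=b$, so $b$ is a torsion point. If $j(C)\in k$, then $C$, $\sigma$, $\phi$ and $b$ are defined over $k$. Otherwise $j(C)$ is transcendental, so ${\rm End}(C)=\Z$ and $\sigma=-1$.
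\end{proof}

\subsection{A congruence at fixed points}

The next lemma lets us ignore the multiplicities of periodic points.

\begin{lemma}\label{lem:congruence}
Assume $p>0$. If $x\in K$ is an isolated fixed point of $g$ with multiplier $\mu$, then $(g')^p\equiv\mu^p$ modulo $g(z)-z$ in the local ring at $x$.
\end{lemma}

\begin{proof}
Let $m$ be the order of $g(z)-z$ at $x$. The case $m=1$ is clear. If $m\geq2$, then $\mu=1$, and $(g'-1)^p$ vanishes to order at least $p(m-1)\geq m$.
\end{proof}

\section{Twisted Thurston operators}\label{sec:twisted}

\noindent Let $\cK$ and $\cT$ be the cotangent and tangent sheaves of $\P^1$. Let $g$ be a separable rational map of degree $d\geq2$, let $\cN$ be a line bundle of degree $m\geq2$, and let $a:\cN\to g^*\cN$ be a morphism. The trace of $1$-forms $g_*:g_*\cK\to\cK$ defines an operator
\[T_a:H^0(\cK\otimes\cN)\to H^0(\cK\otimes\cN),\qquad T_a(s):=g_*(a\,s).\]
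When $\cN$ is $\cK$ with poles allowed on the postcritical set and $a$ is division by $g'$, this is the Thurston operator.

\subsection{The trace formula}

Choose a coordinate $z$ with $g(\infty)\neq\infty$, and a generator $e$ of $\cN$ over the affine line. Define a rational function $\hat a$ by $a(e)=\hat a\,g^*e$. The following is a form of the Woods Hole formula \cite{ab}. We prove it since the fixed points need not be simple.

\begin{lemma}\label{lem:trace}
We have $\displaystyle\Tr T_a=\sum_{g(x)=x}\res_x\frac{\hat a\,\dz}{g(z)-z}$.
\end{lemma}

\begin{proof}
Write $g=A/B$ with coprime polynomials, so that $\deg B=d$. Then $\hat a=\alpha/B^m$ with $\alpha$ a polynomial of degree at most $m(d-1)$. The sections of $\cK\otimes\cN$ are the forms $u\,\dz$ with $u$ a polynomial of degree at most $m-2$. At a generic point $w$, the value of $T_a(u\,\dz)/\dz$ is
\[\sum_{g(x)=w}\res_x\frac{\alpha u\,\dz}{B^{m-1}(A-wB)}=-\sum_{B(x)=0}\res_x\frac{\alpha u\,\dz}{B^{m-1}(A-wB)},\]
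since there is no residue at $\infty$. Near a zero of $B$, expand $1/(A-wB)$ as $\sum w^jB^j/A^{j+1}$. Only the terms with $j\leq m-2$ contribute. Adding the coefficients of $w^j$ for $u=z^j$ gives
\[\Tr T_a=-\sum_{B(x)=0}\res_x\frac{\alpha\,\dz}{B^{m-1}(A-zB)}.\]
A second use of the residue theorem gives the formula.
\end{proof}

\subsection{Multipliers in a finite field}

\begin{proposition}\label{prop:finitefield}
Assume $p>0$, and let $f\in\Rat_D(K)$ be separable. If all the multipliers of $f$ lie in a finite field $\F_q$, then $f$ is special.
\end{proposition}

\begin{proof}
Set $N:=p(q-1)$, $M:=2N+1$ and $\cL:=\cO(M)$. Consider the graded algebra
\[\cA:=\bigoplus_{n\geq0}\cA_n,\qquad \cA_n:={\rm Hom}\bigl(\cL,(f^{\circ n})^*\cL\bigr),\]
in which the product of $a\in\cA_n$ and $a'$ is $(f^{\circ n})^*a'\circ a$. It acts on the right on
\[H:=H^0(\cK\otimes\cL)\quad\text{and}\quad H':=H^0(\cK\otimes\cL\otimes\cT^N),\]
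with $a\in\cA_n$ acting by $T_a$ on $H$ and by $T_{a\otimes(\D f^{\circ n})^N}$ on $H'$. These modules have dimensions $M-1$ and $M-1+2N$.

Let $Z$ be the finite set of periodic points with multiplier $0$. Let $I\subset\cA$ be spanned by the $a\in\cA_n$, $n\geq1$, which vanish on $Z$. This is a two-sided ideal, since $f(Z)=Z$. We claim that
\begin{equation}\label{eq:traces}
\Tr(a|H')=\Tr(a|H)\quad\text{for all }a\in I.
\end{equation}
Indeed, let $a\in I\cap\cA_n$, let $g:=f^{\circ n}$, and apply Lemma \ref{lem:trace}. The numerators are $\hat a\,(g')^N$ and $\hat a$. At a fixed point outside $Z$, we have $(g')^N\equiv1$ modulo $g(z)-z$ by Lemma \ref{lem:congruence}, so the residues agree. A fixed point in $Z$ is simple, and both residues vanish there.

Let $S\subset H'$ be a simple submodule. Fix $g:=f^{\circ n}$ whose degree $d$ satisfies $d\geq M$ and $M(d-1)-{\rm card}(Z)\geq d-1$. For $s\in S\sm\{0\}$, the map $\cA_n\ni a\mapsto s\cdot a$ is induced by a morphism of sheaves
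\[\Phi_s:g_*(\cL^{-1})\otimes\cL\to\cK\otimes\cL\otimes\cT^N\cong\cO(M+2N-2).\]
It is nonzero because $g$ is separable. The bundle $g_*\cO(-M)$ has no sections, and its twist by $\cO(1)$ has no $H^1$. So it is a sum of copies of $\cO(-1)$ and $\cO(-2)$, and $\Phi_s$ is given by binary forms of degrees $2N-1$ and $2N$.

Let $E$ be the greatest common divisor of these forms, and set $r:=2N-\deg E\geq0$. After division by $E$, the ideal they generate contains two coprime forms of degree $r$, hence all forms of degree at least $2r-1$. Since $M-2+r\geq2r-1$, we obtain
\[S\supseteq H^0\bigl(\cO(M+2N-2)(-E)\bigr),\quad\text{a space of dimension }M-1+r.\]

\medskip
\noindent{\bf Case 1: $\dim S\geq M$.} Then $S$ is larger than every composition factor of $H$ and of $H'/S$. By the density theorem, some $t\in\cA$ acts as the identity on $S$ and as zero on all these factors. The ideal $I$ acts nontrivially on $S$. Indeed, $I\cap\cA_n$ is the space of sections of a line bundle of degree at least $d-1$. The direct image of this bundle by $g$ is globally generated, and it is a subsheaf of full rank of the source of $\Phi_s$. So the image of $I$ in ${\rm End}(S)$ is a nonzero two-sided ideal, and some $t'\in I$ has trace $1$ on $S$. Now $tt'\in I$ has trace $1$ on $H'$ and trace $0$ on $H$. This contradicts \eqref{eq:traces}.

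\medskip
\noindent{\bf Case 2: $\dim S=M-1$.} Then $\deg E=2N$, and $S$ consists of all the sections which vanish on $E$. For every $s\in S$, the source of $\Phi_s$ is globally generated, so the image of $\Phi_s$ vanishes on $E$. The trace pairing $g_*\cO\times g_*\cK\to\cK$ is perfect, so $(\D g)^Ns$ vanishes on $g^*E$. The base divisor of $S$ is exactly $E$. Hence $g^*E\leq E+NR_g$, and equality holds since both sides have degree $2Nd$. By \eqref{eq:divisor}, $g$ is special. By Lemma \ref{lem:first}, so is $f$.
\end{proof}

\subsection{Reduction modulo primes}

\begin{proof}[Proof of Theorem \ref{theo:fg}]
Assume the coefficients and the multipliers of $f$ lie in a finitely generated field $L$. Choose a normal ring $R$, finitely generated over $\Z$ and with fraction field $L$, such that $f\in\Rat_D(R)$ is separable at every point of ${\rm Spec}\,R$.

The scheme of fixed points of $f^{\circ n}$ is finite and flat over $R$, and the multiplier is a regular function on it. The roots of the characteristic polynomial of this function lie in $L$ and are integral over $R$, so they lie in $R$. Thus, for each maximal ideal $\mathfrak m$, the multipliers of $f$ modulo $\mathfrak m$ lie in the finite field $R/\mathfrak m$. By Proposition \ref{prop:finitefield}, each of these reductions is special. Closed points are dense in ${\rm Spec}\,R$, so $f$ is special by Lemma \ref{lem:closed}.
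\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:residue}]
By Lemma \ref{lem:closed}, at all places above all but finitely many primes, $f$ has good reduction, and the reduction is separable and not special. Its multipliers are the reductions of those of $f$. Apply Proposition \ref{prop:finitefield}.
\end{proof}

\section{Maps with bad reduction}\label{sec:bad}

\noindent In \S\ref{sec:bad}--\S\ref{sec:continuation}, we assume that $p>0$ and that $K$ is complete for a nontrivial nonarchimedean absolute value which is trivial on $k$. Thus elements of $k^*$ have modulus $1$, and two elements of $k$ at distance less than $1$ are equal. Our goal is the following local statement.

\begin{proposition}\label{prop:local}
Let $f\in\Rat_D(K)$ be separable, without potentially good reduction. If all but finitely many cycles have their multiplier in $k$, then $f^*\Omega=c\,\Omega$ for some pluridifferential $\Omega$ and some $c\in k^*$.
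\end{proposition}

Let $Z$ be the finite set of periodic points whose multiplier is not in $k^*$. The proof has three steps.

\medskip
\noindent{\bf Step 1.} We find a disk or an annulus on which an iterate of $f$ multiplies $\dz$ or $\dz/z$ by a function close to a constant.

\medskip
\noindent{\bf Step 2.} Using the cycles in this domain, we correct the form into an analytic pluridifferential which is multiplied exactly by a constant (\S\ref{sec:livsic}).

\medskip
\noindent{\bf Step 3.} Using homoclinic orbits, we continue a power of it to the whole line (\S\ref{sec:continuation}).

\subsection{The Berkovich line}

Let $\bP$ be the Berkovich projective line over $K$. A {\em direction} at $y\in\bP$ is a component of $\bP\sm\{y\}$. We use the following standard facts \cite{benedetto,fr1}.

\begin{itemize}
\item[(B1)] The space $\bP$ is a compact tree, so the intersection of two connected sets is connected. Two open disks which meet are nested or cover $\bP$.
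\item[(B2)] A nonconstant rational map $G$ is finite and open, and it preserves the types of points. It induces a surjection from the directions at $y$ to those at $G(y)$, and the image of a direction contains the corresponding direction at $G(y)$. Segments lift through any preimage of any of their points. If $Y$ is open and connected, $G$ is a finite map from each component of $G^{-1}(Y)$ onto $Y$.
\item[(B3)] The Julia set $J$ of $f$ is compact and totally invariant, and it contains the type II periodic points of local degree at least $2$. Since $f$ is separable without potentially good reduction, $J$ is infinite and $f$ has at most one exceptional point. Such a point is classical and lies outside $J$, and $f$ is then conjugate to a polynomial. If $y$ is not exceptional, every open set which meets $J$ meets $(f^{\circ n})^{-1}(y)$ for all large $n$.
\end{itemize}

We write $\|\cdot\|_V$ for the supremum norm on $V$. A holomorphic function without zeros on an annulus centered at $0$ has the form $az^j(1+\varepsilon)$ with $|\varepsilon|<1$. We call $az^j$ its {\em dominant monomial}.

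\begin{proposition}\label{prop:normal}
There are an iterate $F$ of $f$, a coordinate $z$, an integer $d\geq2$ and $s>1$ in $|K^*|$ for which one of the following holds.

\smallskip
\noindent{\bf Disk case.} Set $B:=\{|z|\leq1\}$, $V:=\{|z|\leq s\}$, $W:=\{|z|\leq s^d\}$ and $\omega:=\dz$. Then $F$ is holomorphic on $V$, with $\|F\|_B\leq1$ and $\|F-z^d\|_V<s^d$.

\smallskip
\noindent{\bf Annulus case.} Set $B:=\{|z|=1\}$, $V:=\{s^{-1}\leq|z|\leq s\}$, $W:=\{s^{-d}\leq|z|\leq s^d\}$ and $\omega:=\dz/z$. Then $F$ is holomorphic on $V$, with $\|F/z^d-1\|_V<1$, and $J\subset[0,\infty]$. Moreover, there are $r<1<R$ such that each of the disks $\{|z|<R\}$ and $\{|z|>r\}$ has a preimage component, under some iterate of $F$, contained in $W^\circ$.

\smallskip
\noindent In both cases, $B\cap Z=\emptyset$ and $F^*\omega=c\gamma\,\omega$ with $c\in k^*$ and $\|\gamma-1\|_V<1$.
\end{proposition}

Here $V^\circ$ and $W^\circ$ denote the open sets defined by the strict inequalities.

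\subsection{Julia sets not contained in a segment}

Assume $J$ is not contained in a segment. Then some type II point $y$ has three directions $U_1,U_2,U_3$ which meet $J$. By (B3), there is an iterate $G$ of $f$ such that $S:=G^{-1}(y)$ meets each $U_i$. Choose $y_i\in S\cap U_i$ which does not separate $y$ from another point of $S$. A direction at $y_i$ not containing $y$ is a component of $\bP\sm S$, so $G$ maps it properly onto a direction at $y$. Thus, for each $i$, there are at least two indices $j$ for which we may choose an open disk $U_{ij}$, with closure in $U_i$, which $G$ maps properly onto $U_j$.

A point {\em follows the itinerary} $(i_n)_{n\geq0}$ if its $n$-th image under $G$ lies in $U_{i_ni_{n+1}}$ for all $n$. Each index has two successors, so there are infinitely many periodic itineraries. A point follows at most one itinerary. So we may choose a periodic one, of period $m$, such that neither it nor its shifts are followed by a point of $Z$ or by a critical point of $G$.

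Set $F:=G^{\circ m}$ and $V_0:=U_{i_0}$. Pulling back along the itinerary gives an open disk $V_1$, with closure in $V_0$, which $F$ maps properly onto $V_0$. By Rouch\'e's theorem, $F$ has a classical fixed point in $V_1$. Choose $z$ so that this point is $0$ and $V_0=\{|z|<r_0\}$. Let $V_{j+1}=\{|z|<r_{j+1}\}$ be the component of $F^{-1}(V_j)$ containing $0$. The radii $r_j$ decrease strictly. The degrees of $F:V_{j+1}\to V_j$ do not increase, so they equal some $d$ for large $j$. If $d=1$, then $|F'(0)|>1$, which is excluded since $0\notin Z$. So $d\geq2$.

Rescale so that the coefficient of $z^d$ in $F$ is $1$. Then $r_j=r_{j+1}^d$ for large $j$, so $\bigcap V_j=B$ and $F(B)=B$. For large $j$, the $d$ zeros of $F$ in $V_j$ all lie in $B$. Hence $\|F-z^d\|_V<s^d$ when $s$ is close to $1$.

The points of $B$ follow the itinerary. So $B\cap Z=\emptyset$, and $F'$ has no zero on $B$. It has none on $V$ if $s$ is close to $1$. Therefore $F'=c\gamma$ with $c:=F'(0)\in k^*$ and $\|\gamma-1\|_V<1$. This is the disk case.

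\subsection{Julia sets contained in a segment}\label{sec:segment}

Assume $J\subseteq[a,b]$ with $a,b\in J$. The points of $(a,b)$ are those with two directions meeting $J$. By (B2), their preimages have the same property, so $f^{-1}\bigl((a,b)\bigr)\subseteq(a,b)$.

Let $A$ be the component of $\bP\sm\{a,b\}$ containing $(a,b)$. For $G:=f^{\circ n}$, the finite set $S:=G^{-1}\{a,b\}$ lies in $[a,b]$ and contains $a$ and $b$. A component of $G^{-1}(A)$ is a component of $\bP\sm S$ which meets $(a,b)$. So it is the annulus between two consecutive points of $S$, one of which maps to $a$ and the other to $b$. Since $G$ is open, each point of $S$ is an end of such an annulus. By (B3), the number of these annuli tends to infinity with $n$.

For large $n$, we may therefore choose one of them, $A_0$, which avoids $Z$ and is neither the first nor the last. Its ends lie in $(a,b)$, so they have type II or III, and so do $a$ and $b$. Hence $A=\{r<|z|<R\}$ in a suitable coordinate, with $0<r<R<\infty$. On $A_0$, the dominant monomial of $G$ has an exponent $e$ with $|e|\geq2$, since the modulus of $A$ is $|e|$ times that of $A_0$.

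Set $F:=G^{\circ2}$, $d:=e^2$ and $A_1:=A_0\cap G^{-1}(A_0)$. After rescaling, $F=z^d(1+\varepsilon)$ on $A_1=\{r^{1/d}<|z|<R^{1/d}\}$, with $|\varepsilon|<1$ and $r<1<R$. Choose $s$ so that $V\subset A_1$. Since $F(z)-z$ reduces to $z^d-z$, there is a fixed point in $B$. It is not in $Z$, so its multiplier has modulus $1$. As
\[\frac{zF'}{F}=d+\frac{z\varepsilon'}{1+\varepsilon}\quad\text{and}\quad\|z\varepsilon'\|_V<1,\]
we deduce that $d\neq0$ in $k$, and we may take $c:=d$.

Finally, $F^{-1}(b)$ has a point on each side of $B$, since the first and the last components of $F^{-1}(A)$ each have an end mapped to $b$. Pulling back by $F|_{A_1}$, we find points of $(F^{\circ n})^{-1}(b)$ on each side of $B$ which lie in $W^\circ$ for large $n$. The same holds for $a$. So, for each of the disks $\{|z|<R\}$ and $\{|z|>r\}$, the preimage component which contains $B$ lies in $W^\circ$. This is the annulus case, and Proposition \ref{prop:normal} is proved. \qed

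\section{The cohomological equation}\label{sec:livsic}

\noindent We keep the notation of Proposition \ref{prop:normal}. The next statement is a nonarchimedean analogue of Liv\v sic's theorem \cite{livsic}.

\begin{proposition}\label{prop:livsic}
There is a holomorphic function $h$ without zeros on $W$ such that $\Omega:=h\,\omega^p$ satisfies $F^*\Omega=c^p\,\Omega$ on $V$.
\end{proposition}

\begin{proof}
Set $u:=\gamma^{-p}$. We must solve $uh=h\circ F$. At a fixed point of $F^{\circ n}$ in $B$, the multiplier $\mu$ lies in $k$, and $\mu/c^n=\prod_{j<n}\gamma\circ F^{\circ j}$ is at distance less than $1$ from $1$. So $\mu=c^n$. By Lemma \ref{lem:congruence},
\begin{equation}\label{eq:product}
\prod_{j=0}^{n-1}u\circ F^{\circ j}\equiv1\mod F^{\circ n}(z)-z\quad\text{in }\cO(B).
\end{equation}

\medskip
\noindent{\bf A candidate.} For $m=i+dj$ with $0\leq i<d$, set $e_m:=z^iF^j$. Here $m\geq0$ in the disk case, and $m\in\Z$ in the annulus case. There is $\theta<1$ such that $\|e_m-z^m\|_V\leq\theta\|z^m\|_V$ for all $m$. So $(e_m)$ is an orthogonal basis of $\cO(V)$, with $\|e_m\|_V=s^{|m|}$. Define $P:\cO(V)\to\cO(W)$ by
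\[P\Bigl(\sum a_me_m\Bigr):=\sum a_{dj}z^j.\]
Then $P(1)=1$, $\|P\phi\|_W\leq\|\phi\|_V$, and $P\bigl(\phi\cdot(h\circ F)\bigr)=P(\phi)\,h$ for $h\in\cO(W)$.

Let $\ell(h)$ be the constant term of $h\in\cO(W)$. We have $\|h-\ell(h)\|_V\leq s^{1-d}\|h\|_W$ and $\|u-1\|_V<1$. So $P(uh)=\ell(h)+Qh$ for an operator $Q$ on $\cO(W)$ with $\|Q\|<1$. The map $h\mapsto(1+Qh)/\bigl(1+\ell(Qh)\bigr)$ is a contraction of the set $\{\ell(h)=1,\ \|h-1\|_W\leq\|Q\|\}$. Its fixed point $h$ has no zero, and $P(uh)=\kappa h$ with $|\kappa-1|<1$. Define $\eta\in\cO(V)$ by
\[1+\eta:=\frac{uh}{\kappa\cdot h\circ F}.\]
Then $\|\eta\|_V<1$ and $P\eta=0$. By \eqref{eq:product},
\begin{equation}\label{eq:eta}
\prod_{j=0}^{n-1}(1+\eta\circ F^{\circ j})\equiv\kappa^{-n}\mod F^{\circ n}(z)-z.
\end{equation}
If $\eta=0$, then $\kappa=1$ and we are done. Assume $\eta\neq0$.

\medskip
\noindent{\bf Reduction.} Write $\eta=\sum a_me_m$, where only indices not divisible by $d$ occur. Let $\delta$ be a coefficient of largest modulus, so that $0<|\delta|<1$. On $B$, the map $F$ reduces to a monic polynomial $\bar F$ of degree $d$, equal to $z^d$ in the annulus case. The function $\eta/\delta$ reduces to a nonzero finite linear combination $\bar\eta$ of the $z^i\bar F^j$ with $1\leq i<d$.

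Evaluating \eqref{eq:eta} with $n=1$ at a fixed point gives $|\kappa-1|\leq|\delta|$. Now subtract $1$ from \eqref{eq:eta}, divide by $\delta$, and reduce. By Gauss's lemma, for all $n\geq1$,
\begin{equation}\label{eq:sum}
\sum_{j=0}^{n-1}\bar\eta\circ\bar F^{\circ j}\quad\text{is constant modulo }\bar F^{\circ n}(z)-z.
\end{equation}
We show that this fails for large $n$.

\medskip
\noindent{\bf Disk case.} Set $x_j:=\bar F^{\circ j}(z)$, so that $x_{j+n}=x_j$ modulo $\bar F^{\circ n}(z)-z$. The products $x_0^{i_0}\cdots x_{n-1}^{i_{n-1}}$ with $0\leq i_j<d$ have degrees $0,\ldots,d^n-1$, so they form a basis of the quotient ring. For some $t$ independent of $n$, the polynomial $\bar\eta$ is a combination of products $x_0^{i_0}\cdots x_t^{i_t}$ with $i_0\neq0$. Composition with $\bar F$ shifts the indices cyclically. If $n>2t$, the shifts of these products are pairwise distinct basis elements, all different from $1$. This contradicts \eqref{eq:sum}.

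\medskip
\noindent{\bf Annulus case.} Now $\bar\eta$ is a Laurent polynomial with no exponent divisible by $d$, and we compute modulo $z^{d^n-1}-1$. Let $m,m'$ be exponents of $\bar\eta$, and suppose $m'd^j\equiv m$ modulo $d^n-1$, with $0\leq j<n$ and $n$ large. If $j\leq n/2$, then $m'd^j=m$, so $j=0$ and $m'=m$. If $j>n/2$, multiplying by $d^{n-j}$ gives $m'=md^{n-j}$, which is impossible. So the term $z^m$ does not cancel in the sum. This contradicts \eqref{eq:sum}.
\end{proof}

\section{Analytic continuation}\label{sec:continuation}

\noindent Let $x\in\bP$ be the Gauss point of the coordinate $z$. It is fixed by $F$ with local degree $d$, so $x\in J$. From now on, $G$ denotes an iterate of $F$, possibly the identity.

\subsection{Homoclinic orbits}

\begin{lemma}\label{lem:homoclinic}
If $y\in W^\circ$ and $G(y)=x$, then $\phi:=G^*\Omega/\Omega$ is constant near $y$.
\end{lemma}

\begin{proof}
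This is Proposition \ref{prop:livsic} if $y=x$. Otherwise, set $b:=|z(y)|$. In the disk case, $b>1$, since no point of $B\sm\{x\}$ is mapped to $x$. In the annulus case, $y\in J\subset[0,\infty]$, so $b\neq1$; replacing $z$ by $1/z$, we may assume $b>1$. Thus $1<b<s^d$.

Choose a direction at $y$ which corresponds under $G$ to the direction of $\infty$ at $x$. Choose a coordinate $t$ in which $y$ is the Gauss point and this direction is $\{|t|>1\}$. On a thin annulus $\{1<|t|<1+\epsilon\}$, the functions $G$, $z$ and $\phi$ have dominant monomials, with
\[|G|=|t|^e\quad(e\geq1)\quad\text{and}\quad|z|=b|t|^\sigma.\]
For large $n$, define $\rho_n>1$ by $\rho_n^{ed^n}=b\rho_n^\sigma$. These radii are distinct and tend to $1$, so $b\rho_n^\sigma<s^d$ for large $n$. On the circle $|t|=\rho_n$, the map $F^{\circ j}\circ G$ has modulus $\rho_n^{ed^j}$ for $j\leq n$, and takes its values in $V$ for $j<n$. There, $F^{\circ n}\circ G$ and $z$ have the same modulus and different dominant exponents. So they agree at a classical point $z_n$ of this circle.

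The points $z_n$ are periodic and distinct, so $z_n\notin Z$ for large $n$. The multiplier $\mu_n\in k^*$ of $F^{\circ n}\circ G$ at $z_n$ satisfies $\mu_n^p=c^{pn}\phi(z_n)$. Hence $\phi(z_n)\in k^*$. In particular $|\phi|=1$ on infinitely many of the circles, so the dominant monomial of $\phi$ is a constant of modulus $1$. The values $\phi(z_n)$ are then at mutual distance less than $1$, so they all equal some $\phi_0$. A nonzero meromorphic function near $y$ has no zero on $\{1<|t|<1+\epsilon\}$ for small $\epsilon$. Therefore $\phi=\phi_0$.
\end{proof}

\subsection{Canonical pluridifferentials}

Let $\Omega_1$ and $\Omega_2$ be nonzero meromorphic pluridifferentials of weights $N_1$ and $N_2$ on a connected open set. We write $\Omega_1\sim\Omega_2$ if $\Omega_1^{N_2}/\Omega_2^{N_1}$ is constant. This equivalence relation may be tested on any nonempty open subset, and after pulling back.

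The backward orbit $X$ of $x$ under $F$ is dense in $J$. If $y\in X$ and $G(y)=x$, the class of the germ of $G^*\Omega$ at $y$ does not depend on $G$. Call a pluridifferential on a connected open set $Y$ meeting $J$ {\em canonical} if its germ at each $y\in X\cap Y$ lies in this class. By Lemma \ref{lem:homoclinic}, $\Omega$ is canonical on $W^\circ$.

Let $Y$ be open and connected, and let $Y'$ be a component of $G^{-1}(Y)$, mapped with degree $m$. If $\Omega_1=\phi\cdot G^*(\dz)^N$ on $Y'$, its {\em norm} is the pluridifferential ${\rm Norm}_{Y'/Y}(\phi)\,(\dz)^{Nm}$ on $Y$. Call $Y$ {\em reachable} if, for some $G$, a component of $G^{-1}(Y)$ lies in $W^\circ$.

\begin{lemma}\label{lem:canonical}\leavevmode
\begin{enumerate}
\item If $\Omega_1$ and $\Omega_2$ are canonical on $Y_1$ and $Y_2$, then $\Omega_1\sim G^*\Omega_2$ on each component of $Y_1\cap G^{-1}(Y_2)$ which meets $J$.
\item Let $Y'$ and $\Omega_1$ be as in the definition of the norm, and let $\Omega_0$ be defined on a connected open set $Y_0\subseteq Y$. If $\Omega_1\sim G^*\Omega_0$ on each component of $Y'\cap G^{-1}(Y_0)$, then the norm of $\Omega_1$ is equivalent to $\Omega_0$ on $Y_0$.
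\item A reachable set which meets $J$ carries a canonical pluridifferential.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compare the germs at a point of $X$ in the component. Part (2) holds because the norm is multiplicative and the norm of $\phi_0\circ G$ is a power of $\phi_0$. For (3), take the norm of $\Omega$ and apply (2) near each point of $X\cap Y$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

It suffices to find a rational pluridifferential equivalent to $\Omega$ near $x$. Indeed, $F^*$ then multiplies it by an element of $k^*$, and Lemma \ref{lem:first} applies. Meromorphic pluridifferentials on $\bP$ are rational. So it also suffices to cover $\bP$ by two open disks carrying pluridifferentials which are equivalent on the intersection, one of them being canonical on a disk containing $x$. Suitable multiples of their powers then glue together.

\medskip
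\noindent{\bf Case 1: the annulus case.} The disks $\{|z|<R\}$ and $\{|z|>r\}$ are reachable and both contain $x$. We conclude by Lemma \ref{lem:canonical}, parts (3) and (1).

\medskip
\noindent{\bf Case 2: the disk case, with no exceptional point.} The open sets $F^{\circ n}(V^\circ)$ increase, and they cover $\bP$ by (B3). So $G(V^\circ)=\bP$ for some $G$. Since $G$ is finite, we may choose two open disks $W_1,W_2$ with $V^\circ\subseteq W_i\subseteq W^\circ$, whose boundary points have distinct images $t_1,t_2$ under $G$.

Let $Y_1$ be the direction at $t_1$ containing $t_2$, and let $Y_2$ be the direction at $t_2$ containing $t_1$. These disks cover $\bP$. Some component of $G^{-1}(Y_i)$ meets $W_i$. It avoids $\partial W_i$, so it lies in $W_i$. Thus $Y_1$ and $Y_2$ are reachable.

Assume first that both disks meet $J$, and let $\Omega_i$ be canonical on $Y_i$. If $Y_1\cap Y_2$ meets $J$, we are done by Lemma \ref{lem:canonical}(1). Otherwise, choose $j_i\in J\cap Y_i$. The segment $\Sigma:=[j_1,j_2]$ contains $[t_2,t_1]$. Lift it by $G$ to a segment $\Sigma'$ through a preimage of $t_1$ in $W_1$. This is the only point of $\Sigma'$ above $t_1$, so $\Sigma'$ avoids $\partial W_1$ and lies in $W_1$. The part of $\Sigma'$ above $\Sigma\cap Y_i$ is connected and meets $J$. By Lemma \ref{lem:canonical}(1), $\Omega\sim G^*\Omega_i$ near it. Looking above a point of $(t_2,t_1)$, we obtain $\Omega_1\sim\Omega_2$ on $Y_1\cap Y_2$.

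Assume now that one of the disks, say $Y_2$, avoids $J$. Then $J\subset Y_1$. The disks $Y_1$ and $W^\circ$ contain $x$ and carry canonical pluridifferentials. If they cover $\bP$, we are done. Otherwise they are nested. Let $Y$ be the larger one, with canonical pluridifferential $\Omega_1$. Let $Y_2'\subset W^\circ\subseteq Y$ be a component of $G^{-1}(Y_2)$. Each component of $G^{-1}(Y)$ meets $J\subset Y$, and its intersection with $Y$ is connected. By Lemma \ref{lem:canonical}(1), $\Omega_1\sim G^*\Omega_1$ on every component of $Y\cap G^{-1}(Y)$. By Lemma \ref{lem:canonical}(2), the norm of $\Omega_1$ from $Y_2'$ to $Y_2$ is equivalent to $\Omega_1$ on $Y\cap Y_2$. As $Y\cup Y_2=\bP$, we are done.

\medskip
\noindent{\bf Case 3: the disk case, with an exceptional point.} This point is critical and is its own only preimage. It is not in $W$, since $F(V)=W$ and $F'$ has no zero on $V$. Move it to $\infty$, so that $F$ is a polynomial, of degree $\Delta$ say.

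The disks $F^{\circ n}(W^\circ)$ are reachable and exhaust the affine line. Let $Y$ be a large one, so that $F^{-1}(Y)$ is a disk in $Y$ and $Y=F^{-1}(F(Y))$. Let $h\,(\dz)^N$ be canonical on $Y$. By Lemma \ref{lem:canonical}(1), there is $\kappa\in K^*$ such that
\begin{equation}\label{eq:poly}
(h\circ F)\cdot(F')^N=\kappa h\quad\text{on }F^{-1}(Y).
\end{equation}
Since $F$ is separable, some polynomial $a$ has nonzero trace under $F$. The function $\Tr\bigl(\kappa ah/(F')^N\bigr)/\Tr(a)$ is meromorphic on $F(Y)$ and equals $h$ on $Y$. Repeating this, we extend $h$ and \eqref{eq:poly} to the affine line.

Let $\nu(\rho)$ be the number of zeros of $h$ on the circle $|z|=\rho$. For large $\rho$, the map $F$ is an unramified cover of degree $\Delta$ from this circle to a larger one, of radius $\rho'$. By \eqref{eq:poly}, $\nu(\rho)=\Delta\,\nu(\rho')$. So $\nu(\rho)$ is divisible by every power of $\Delta$, and it vanishes. The same holds for poles. A meromorphic function on the affine line with finitely many zeros and poles is rational. This completes the proof of Proposition \ref{prop:local}. \qed

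\subsection{Isospectral families}

We return to arbitrary algebraically closed fields $k\subset K$ of characteristic $p>0$.

\begin{proof}[Proof of Theorem \ref{theo:iso}]
By \cite{silverman}, there is an affine scheme ${\rm M}_D=\Rat_D/{\rm SL}_2$ over $\Z$ whose points in an algebraically closed field are the conjugacy classes. Since $f$ is not isotrivial, some regular function $\tau$ on ${\rm M}_D$ has $\tau(f)\notin k$. Choose an absolute value on $K$, trivial on $k$, with $|\tau(f)|>1$. Over the completion, $f$ does not have potentially good reduction, since $\tau$ takes integral values on maps with good reduction.

Proposition \ref{prop:local} gives $c\in k^*$, an integer $N$, and a nonzero rational function $h$ over the completion, with $(h\circ f)(f')^N=ch$. By the Nullstellensatz, this equation has a nonzero solution over $K$.
\end{proof}

Corollary \ref{coro:tame} follows from Theorem \ref{theo:iso} and Lemma \ref{lem:tame}.

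\begin{proof}[Proof of Corollary \ref{coro:finite}]
The pairs of maps with the same multipliers for the first $n$ iterates form a decreasing sequence of closed subsets of $\Rat_D\times\Rat_D$ over $\Z$. Choose $n$ beyond which this sequence is constant.

By Lemma \ref{lem:closed}, the separable maps which are not special, and which have given multipliers for the first $n$ iterates, form a locally closed set $Y$ over $k$. The generic point of any irreducible subvariety of $Y$ is separable and not special, and all its multipliers lie in $k$. By Theorem \ref{theo:iso}, it is isotrivial. So a dense open part of this subvariety lies in a single conjugacy class. By noetherian induction, $Y$ meets only finitely many classes.
\end{proof}

\section{Postcritically finite maps}\label{sec:pcf}

\noindent Assume $p>0$. Let $\cQ$ be the space of rational quadratic differentials with simple poles, and let $\cQ(X)$ consist of those with poles in $X$. Let $f$ be tamely ramified, with finite postcritical set $\pf$. In formal coordinates $f$ is locally a power map, so the Thurston operator $f_*$ preserves $\cQ(X)$ for every forward invariant set $X\supseteq\pf$, as it does over $\C$.

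\begin{corollary}\label{coro:eigen}
If all the eigenvalues of $f_*:\cQ\to\cQ$ lie in $k$, then $f$ is isotrivial or a flexible Latt\`es map.
\end{corollary}

\begin{proof}
We may assume ${\rm card}(\pf)\geq3$, since otherwise $f$ is conjugate to $z^{\pm D}$. Let $C$ be a cycle outside $\pf$, of period $m$ and multiplier $\mu$. As in \cite{bek}, residues identify $\cQ(\pf\cup C)/\cQ(\pf)$ with the sum of the cotangent spaces along $C$, on which $(f_*)^m$ acts by $1/\mu$. So $\mu\in k$, and Corollary \ref{coro:tame} applies.
\end{proof}

Over $\C$ the eigenvalues are always algebraic \cite{bek}. In characteristic $p$ they need not be. Other results on postcritically finite maps in characteristic $p$ may be found in \cite{ingram,pink}.

\begin{example}
Let $p=3$ and $k=\overline{\F}_3$, and let $a$ be transcendental over $k$. Consider the cubic map
\[f(z):=-\frac{z^2(az+1+a)}{(1+a)z+1},\qquad f'(z)=\frac{(1+a)\,z(z-1)(az-1)}{\bigl((1+a)z+1\bigr)^2}.\]
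Its critical points are $0$, $1$, $1/a$ and $\infty$. Each has local degree $2$, and each is fixed. So $f$ is tamely ramified and postcritically finite. It is not isotrivial, since the cross-ratio of its critical points is not in $k$. It is not a flexible Latt\`es map, since its degree is not a square. Thus Thurston rigidity fails for tamely ramified maps. By Corollary \ref{coro:eigen}, the operator $f_*$ has a transcendental eigenvalue.
\end{example}

\section{Questions for further study}\label{sec:questions}

\subsection{Postcritically finite families}

The example of \S\ref{sec:pcf} is not special, so Theorem \ref{theo:list} does not account for it.

\begin{question}
Which tamely ramified postcritically finite maps in characteristic $p$ belong to nontrivial postcritically finite families?
\end{question}

\subsection{Maps over finite fields}

By Proposition \ref{prop:finitefield}, the multipliers of a separable map over $\F_q$ which is not special have unbounded degree over $\F_q$.

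\begin{question}
For such a map, is the largest degree of a multiplier of period $n$ exponential in $n$?
\end{question}

\subsection{Fibers of the multiplier map}

Corollary \ref{coro:finite} gives finiteness, but it does not describe the fibers.

\begin{question}
In characteristic $p$, is a generic map of degree $D$ determined up to conjugacy by its multipliers?
\end{question}

\end{document}
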